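# List decoding polynomial codes on arbitrary product sets up to the minimum distance

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a code obtained by evaluating the span of a set of monomials on a product set $S_1\times\cdots\times S_m$. Reed–Muller, weighted Reed–Muller and Massey–Costello–Justesen codes are of this form. Let $\delta$ be the relative designed distance, which is the true distance in these examples. We prove two theorems.

1. For fixed $m$ and $\varepsilon>0$, in characteristic zero or larger than the individual degrees, every such code can be list decoded from a $\delta-\varepsilon$ fraction of errors in deterministic polynomial time.
2. Over every finite field and for unrestricted $m$, every such code can be list decoded up to the Johnson radius $1-\sqrt{1-\delta}$ in polynomial time.

The second theorem solves an open problem of Kim and Kopparty. Neither radius can be improved in its generality.

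## 1. Introduction

Let $\mathbb F$ be a field and let $S=S_1\times\cdots\times S_m\subseteq\mathbb F^m$, with $n_i=|S_i|\ge2$ and $N=|S|$. Let $\mathbb M$ be a nonempty set of exponent vectors $e$ with $0\le e_i<n_i$. A *codeword* is a polynomial in the span of $\{x^e:e\in\mathbb M\}$, identified with its values on $S$. Put

$$d=\min_{e\in\mathbb M}\prod_{i=1}^m(n_i-e_i),\qquad \delta=d/N .$$

The *footprint bound* says that a polynomial with lexicographic leading exponent $e$, where $e_i<n_i$, is nonzero at no fewer than $\prod(n_i-e_i)$ points of $S$. So the code has distance at least $d$. Equality holds when $\mathbb M$ is closed downwards [GT, §2]. The Reed–Muller code of total degree $k<n$ on a grid of side $n$ has $\delta=1-k/n$.

We treat list decoding as a case of list recovery. The input is a set $L_a\subseteq\mathbb F$ of size at most $\ell$ for each $a\in S$, and

$$\operatorname{agr}(f)=\#\{a\in S:f(a)\in L_a\}.$$

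List decoding is the case $\ell=1$.

### Previous results

**General product sets.** For Reed–Muller codes, interpolation in $m+1$ variables reaches radius $1-(1-\delta)^{1/(m+1)}$ (see [PW, AS, KK]). Geil and Thomsen [GT] extended this method to all the codes above. They proved the radius $1-(1-\delta)^{1/3}$ for a family of bivariate weighted Reed–Muller codes.

Kim and Kopparty [KK] decoded Reed–Muller codes with $k<n$ up to $\delta/2$. Their first open problem asks for the Johnson radius, and [V] records it as still open. Pellikaan and Wu [PW] had reached that radius on the special set $S=\mathbb F_q^m$.

There are stronger results for tensor products [GGR], for multiplicity codes, whose encoding includes many derivatives [BHKS], and for constant degree over a fixed prime field [BL]. They do not cover the general problem.

**One variable.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] recently decoded Reed–Solomon codes over $\mathbb F_q$ up to radius $\delta-\varepsilon$ in time $q^{O(1)}$, in large characteristic. Jeronimo [J] bounded the list size independently of $q$. See also [HKS].

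### New results

**Theorem 1.** *Fix $m,\ell\ge1$ and $\varepsilon>0$. Suppose that $\operatorname{char}\mathbb F$ is zero or exceeds every entry of every $e\in\mathbb M$. A deterministic algorithm finds all codewords $f$ with*
$$\operatorname{agr}(f)\ge(1-\delta+\varepsilon)N$$
*using $N^{O_{m,\ell,\varepsilon}(1)}$ field operations. In particular there are $N^{O_{m,\ell,\varepsilon}(1)}$ such codewords.*

The hypothesis holds for every such code over a prime field. The operation count does not depend on the field.

**Theorem 2.** *Let $\mathbb F=\mathbb F_q$ be any finite field, and let $m$ and $\ell$ be arbitrary. All codewords $f$ with*
$$\operatorname{agr}(f)>\sqrt{\ell(1-\delta)}\;N$$
*can be found in expected time $\operatorname{poly}(N,\ell,\log q)$. Randomness is used only to find roots of univariate polynomials.*

For example, take a bivariate code with $\delta=1/2$. The radius of [GT] is $0.206$ and unique decoding gives $0.25$. Theorem 2 gives $0.292$, and Theorem 1 gives $0.5-\varepsilon$.

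### Sharpness

* If $d$ is the true distance, the ball of radius $d$ about zero contains at least $|\mathbb F|$ codewords. So Theorem 1 fails at radius $\delta$.
* In fixed characteristic, some constant-rate Reed–Solomon codes have superpolynomial lists at the Johnson radius plus $o(1)$ [AGG, Theorem 1.1]. So Theorem 1 needs a hypothesis on the characteristic, and for $\ell=1$ the radius of Theorem 2 cannot be increased by a constant.
* The list size in Theorem 1 cannot be made constant, even over prime fields [AGG].
* The exponent in Theorem 1 must depend on $m$, at least for $\ell\ge4$. Take a prime $p\equiv1\pmod3$, $S=\mathbb F_p^m$ and total degree $2(p-1)/3$. The polynomials $g^{(p-1)/3}$ with $\deg g\le2$ take values in one set of size four, and there are at least $N^{(m+3)/2}$ of them.

Our exponent in Theorem 1 is very large. We do not know whether it must depend on $m$ when $\ell=1$.

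### Methods and credit

Theorem 1 starts from the hidden-derivative idea of [BCPZZ]: interpolate a differential equation for $f$, although no derivatives are received. The main new step is an iteration. Suppose $f$ satisfies a known equation on some axis-parallel subgrid. Then the next interpolant, evaluated at $f$, can be forced to vanish to high order on that subgrid at negligible cost. A footprint bound with multiplicities shows that these subgrids keep spreading until $f$ satisfies an equation globally. The elimination of high derivatives is Ritt's classical reduction, used for decoding in [Kop, J].

Theorem 2 determines one coefficient at a time, as in [KK] and in recursive list decoding [DS]. The difficulty is to bound the number of partial solutions. We attach to each of them a random word and show that these words obey the Johnson bound. Covering arguments with pseudocodewords appear in a different setting in [JST].

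## 2. Notation and quoted results

Write $t_+=\max(t,0)$.

**The grid tree.** A *node of level $j$*, for $0\le j\le m$, is a tuple $v\in S_{j+1}\times\cdots\times S_m$. For $j\ge1$ its children are the nodes $(a,v)$ with $a\in S_j$. The root has level $m$ and the leaves are the points of $S$. Nodes of levels $1,\dots,m-1$ are *intermediate*.

For a polynomial $G$, let $G|_v$ be the result of substituting $v$ for $(x_{j+1},\dots,x_m)$. The child $(a,v)$ is a *$\mu$-fold zero* of $G$ if $(x_j-a)^\mu$ divides $G|_v$.

We use four published results.

**(F1)** [RBG] The *zero pattern* of polynomials $h_1,\dots,h_M$ at a point is the set of indices of those that vanish there. Over any field, $M$ polynomials of degree at most $D$ in $t$ variables have at most $\binom{MD+t}{t}$ zero patterns.

**(F2)** [Kol] If polynomials $h_i$ of degree at most $D$ in $t\ge2$ variables have no common zero over $\overline{\mathbb F}$, then $1=\sum g_ih_i$ with $\deg(g_ih_i)\le\max(3,D)^t$.

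**(F3)** [GS, KV] Given nonnegative integer weights $w(a,c)$ on $\mathbb F_q^2$ and $k\ge0$, one can find all $P$ of degree at most $k$ with
$$\sum_a w(a,P(a))>\Big(k\sum_{a,c}w(a,c)(w(a,c)+1)\Big)^{1/2}$$
in expected time $\operatorname{poly}(k,\sum w,\log q)$. Their number is $\operatorname{poly}(\sum w)$. Randomness is needed only for univariate root finding. (The case $k=0$ is trivial.)

**(F4)** [KTK] In polynomial time one can decide whether a rational polyhedron is empty and, if it is not, find its point of least Euclidean norm.

## 3. Three lemmas for Theorem 1

### 3.1 A partition inequality

Let $\pi(W,k)$ be the number of integer partitions of size at most $W$ with at most $k$ parts. Give the variable $Y_s$ weight $s$. Among monomials of weight at most $W$, the number $\pi(W,k)$ counts each of the following:

* those of degree exactly $k$ in $Y_0,Y_1,Y_2,\dots$;
* those of degree at most $k$ in $Y_1,Y_2,\dots$.

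**Lemma 3.** *Let $1/\eta$ and $C$ be positive integers, and let $c>0$. There are integers $\mu\ge2$ and $W\ge0$ such that $B=(1+\eta)\mu$ is an integer and*
$$\pi(W+\mu,B)+(W+\mu)^C\,\pi(W,\mu)<c\sum_{k=0}^B\pi(W,k).\tag{1}$$

*Proof.* Fix $\alpha>0$ with $e^{-\eta\alpha}<c$. Let $\mu\to\infty$ through multiples of $1/\eta$, and put $z=e^{-\alpha/\mu}$. Then $\zeta=z^B=e^{-(1+\eta)\alpha}$ is constant. Define
$$\Phi_k=\sum_{W\ge0}\pi(W,k)z^W=\frac1{1-z}\prod_{i=1}^k\frac1{1-z^i}.$$
Multiply each term of (1) by $z^W/\Phi_B$ and sum over $W\ge0$. It suffices to prove the resulting inequality for large $\mu$.

The first term contributes at most $z^{-\mu}=e^\alpha$.

The second contributes $(\Phi_\mu/\Phi_B)\,\mathbb E(X+\mu)^C$, where $\Pr[X=W]=\pi(W,\mu)z^W/\Phi_\mu$. By the product formula, $X$ is a sum of $\mu+1$ nonnegative variables, each of which is at least $y$ with probability at most $e^{-\alpha y/\mu}$. Minkowski's inequality gives $\mathbb E(X+\mu)^C=O(\mu^{2C})$. Also $\Phi_\mu/\Phi_B\le(1-\zeta)^{\eta\mu}$. So this contribution tends to zero.

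For fixed $i$ we have $\Phi_{B-i}/\Phi_B\to(1-\zeta)^i$. Hence the contribution of the right side has lower limit at least $c/\zeta>e^\alpha$. ∎

### 3.2 A footprint bound with multiplicities

**Lemma 4.** *Let $G\in\mathbb F[x_1,\dots,x_m]$ be nonzero and let $E\subseteq S$. Suppose that:*

1. *every leaf outside $E$ is a $\mu$-fold zero of $G$;*
2. *if $v$ is intermediate and $G|_v=0$, then $v$ is a $\mu$-fold zero of $G$ or all leaves below $v$ lie in $E$.*

*Then some monomial $x^\gamma$ of $G$ satisfies $\prod_i(n_i-\gamma_i/\mu)_+\le|E|$.*

*Proof.* Let $E_v$ be the part of $E$ below $v$. We show by induction on the level $j\ge1$ of $v$ that, if $G|_v\neq0$, then $G|_v$ has a monomial with $\prod_{i\le j}(n_i-\gamma_i/\mu)_+\le|E_v|$.

Let $z$ be the number of children of $v$ that are $\mu$-fold zeros. View $G|_v$ as a polynomial in $x_1,\dots,x_{j-1}$ over $\mathbb F[x_j]$. Each nonzero coefficient has degree at least $\mu z$. Among the monomials with nonzero coefficient, choose one minimizing
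$$\Pi=\prod_{i<j}(n_i-\gamma_i/\mu)_+ ,$$
and let $\gamma_j\ge\mu z$ be the degree of its coefficient.

Each of the other $n_j-z$ children $u$ has $|E_u|\ge\Pi$. For $j=1$ this is hypothesis 1. For $j>1$ and $G|_u=0$ it follows from hypothesis 2. For $j>1$ and $G|_u\ne0$ it follows by induction, since every monomial of $G|_u$ took part in the minimization. Therefore $|E_v|\ge(n_j-z)\Pi\ge(n_j-\gamma_j/\mu)_+\Pi$. ∎

### 3.3 Eliminating high derivatives

Introduce variables $Y_\gamma$ for $\gamma\in\mathbb N^m$, and let $\mathbf 1_i$ be the $i$th unit vector. Extend $\partial_i=\partial/\partial x_i$ to a derivation $D_i$ of $\mathbb F[x,Y]$ by $D_iY_\gamma=Y_{\gamma+\mathbf 1_i}$. Let $Q[f]$ denote the substitution $Y_\gamma=\partial^\gamma f$. Then $(D_iQ)[f]=\partial_i(Q[f])$.

A polynomial has *size at most $b$* if its total degree in $Y$ is at most $b$ and its degree in each $x_i$ is at most $bn_i$. Size is subadditive under products and does not increase under differentiation.

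An *$x_i$-equation* is a polynomial $P$ in $x$ and the variables $Y_{s\mathbf 1_i}$, $s\ge0$. If some $Y$ occurs in $P$, its *order* is the largest $r$ such that $Y_{r\mathbf 1_i}$ occurs, and its *separant* is $\partial P/\partial Y_{r\mathbf 1_i}$. We call $f$ a *regular solution* of $P$ if $P[f]=0$ and the separant $\sigma$ has $\sigma[f]\ne0$.

Let $Q\neq0$ be an equation of size at most $b$, in characteristic zero or greater than $b$. Taking separants repeatedly leads in at most $b$ steps to a nonzero element of $\mathbb F[x]$. The equations before this last one, starting with $Q$, form the *chain* of $Q$. Considering the last member that vanishes at $f$ gives:

$$\text{if }Q[f]=0,\text{ then }f\text{ is a regular solution of a member of the chain of }Q.\tag{2}$$

Now fix $1\le k\le m$ and regard $\mathbb N^k$ as the first $k$ coordinates of $\mathbb N^m$. For $i\le k$, let $P_i$ be an $x_i$-equation of size at most $b$, with order $r_i$ and separant $\sigma_i$. For $\gamma\in\mathbb N^k$ put
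$$\sigma=\prod_{i\le k}\sigma_i,\qquad \operatorname{ex}(\gamma)=\sum_{i\le k}(\gamma_i-r_i)_+,\qquad\phi(\gamma)=|\gamma|\operatorname{ex}(\gamma),$$
where $|\gamma|=\sum\gamma_i$. Call $\gamma$ *low* if $\operatorname{ex}(\gamma)=0$, and *high* otherwise.

For each high $\gamma$, choose $i$ with $\gamma_i>r_i$ and put $\Theta_\gamma=D^{\gamma-r_i\mathbf 1_i}P_i$. Introduce a new variable $Z_\gamma$ of weight $\operatorname{ex}(\gamma)$. The variables $Z$ do not count towards size. For low $\gamma$ put $H_\gamma=Y_\gamma$.

**Lemma 5.** *For every high $\gamma$ there is a polynomial $H_\gamma$ in the low $Y$'s, the $Z$'s and the $x$-variables occurring in $P_1,\dots,P_k$, of size at most $kb\,\phi(\gamma)$ and $Z$-weight at most $\operatorname{ex}(\gamma)$, such that*
$$\sigma^{\phi(\gamma)}Y_\gamma=H_\gamma\big|_{Z=\Theta}.$$

*Proof.* Use induction on $|\gamma|$. Let $i$ be the chosen index. By the Leibniz rule, $\Theta_\gamma=\sigma_iY_\gamma+R$, where each term of $R$ has the form $c\,x^\alpha\prod_lY_{\beta_l}$ with
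$$\beta_l=s_l\mathbf 1_i+\nu_l\ne\gamma,\qquad s_l\le r_i,\qquad\sum_l\nu_l\le\gamma-r_i\mathbf 1_i .$$
Thus $\beta_l\le\gamma$ coordinatewise, and $|\beta_l|<|\gamma|$.

We also have $\sum_l\operatorname{ex}(\beta_l)\le\operatorname{ex}(\gamma)$. In coordinate $i$ this holds because $s_l\le r_i$. In any other coordinate $j$ it holds because $t\mapsto(t-r_j)_+$ is superadditive. Consequently
$$\sum_l\phi(\beta_l)\le(|\gamma|-1)\operatorname{ex}(\gamma)\le\phi(\gamma)-1 .$$
So we may define, summing over the terms of $R$,
$$H_\gamma=\frac{\sigma}{\sigma_i}\Big(\sigma^{\phi(\gamma)-1}Z_\gamma-\sum c\,x^\alpha\,\sigma^{\phi(\gamma)-1-\sum_l\phi(\beta_l)}\prod_lH_{\beta_l}\Big).\tag{3}$$
The identity and the weight bound follow by induction.

For the size, $\sigma/\sigma_i$ contributes at most $(k-1)b$. In each term, $x^\alpha$ and the low factors together contribute at most $b$. The remaining factors contribute at most $kb(\phi(\gamma)-1)$. ∎

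## 4. Finding differential equations

Call a codeword *close* if $\operatorname{agr}(f)\ge(1-\delta+\varepsilon)N$. In Sections 4 and 5, constants depend only on $m,\ell,\varepsilon$.

**Proposition 6.** *There are constants $J,b_0$ with the following property. In characteristic zero or greater than $b_0$, one can compute with $N^{O(1)}$ field operations nonzero $x_1$-equations $Q_1,\dots,Q_J$, of size and order at most $b_0$, such that every close $f$ satisfies $Q_t[f]=0$ for some $t$.*

*Proof.* Choose an integer $J>4m/\varepsilon$ and put $\eta=1/J$. Write $Y_s$ for $Y_{s\mathbf 1_1}$.

We construct the $Q_t$ in order, with constants $\mu_t$, $W_t$ and $B_t=(1+\eta)\mu_t$. At the end, $b_0$ is the largest of all the $B_t$ and $W_t$. The following properties will hold for every polynomial $f$.

* **(P)** If $f(a)\in L_a$, then the leaf $a$ is a $\mu_t$-fold zero of $Q_t[f]$.
* **(I)** If $v$ is intermediate and some $s<t$ has $Q_s|_v\ne0$ and $Q_s[f]|_v=0$, then $v$ is a $\mu_t$-fold zero of $Q_t[f]$.

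Fix $t$ and omit it from $\mu,W,B$. Let $b\ge1$ be a constant bounding all $B_s,W_s$ with $s<t$.

**Step 1: the unknowns.** Let $Q$ range over the span of the monomials $x^\gamma Y^\lambda$ such that $Y^\lambda$ has degree at most $B$ and weight at most $W$, and
$$\gamma_1\le\eta\mu n_1,\qquad \gamma_i\le\eta n_i\quad(i\ge2).$$
Such a $Q$ has size at most $B$ and order at most $W$. The space has dimension at least
$$\eta^m\mu N\sum_{k=0}^B\pi(W,k).\tag{4}$$

**Step 2: conditions for (P).** For each $a\in S$, $w\in L_a$ and $0\le i<\mu$, require that $D_1^iQ$ become the zero polynomial in $Y_1,Y_2,\dots$ after substituting $x=a$ and $Y_0=w$.

If $f(a)=w$, this gives $\partial_1^i(Q[f])(a)=0$ for all $i<\mu$. Since the characteristic is zero or exceeds $\mu$, (P) follows.

The polynomial $D_1^iQ$ has $Y$-degree at most $B$ and weight at most $W+\mu$. So the number of homogeneous linear conditions is at most
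$$\ell N\mu\,\pi(W+\mu,B).\tag{5}$$

**Step 3: conditions for (I).** Take an intermediate node $v=(a,v')$ of level $j$, an index $s<t$ with $Q_s|_v\ne0$, and a member $P$ of the chain of $Q_s|_v$. Its only $x$-variables are $x_1,\dots,x_j$. Let $r\le b$ be its order and $\sigma$ its separant.

Apply Lemma 5 with $k=1$. A monomial $\prod_lY_{i_l}$ of weight at most $W$ has $\sum\phi(i_l)\le\sum i_l^2\le W^2$. In $Q|_{v'}$, replace each such monomial by $\sigma^{W^2-\sum\phi(i_l)}\prod_lH_{i_l}$. This produces a polynomial
$$\widetilde Q\in\mathbb F[x_1,\dots,x_{j+1},\,Y_0,\dots,Y_r,\,Z_{r+1},Z_{r+2},\dots]$$
that depends linearly on $Q$. It has size at most $B+bW^2$ and $Z$-weight at most $W$, and
$$\sigma^{W^2}Q|_{v'}=\widetilde Q\big|_{Z=\Theta}.\tag{6}$$

Put $y=x_{j+1}-a$. We require that, in $\widetilde Q$, *the coefficient of every $Z$-monomial of degree less than $\mu$ be divisible by $y^\mu$.*

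To see that this gives (I), suppose $Q_s[f]|_v=0$. The node $v$ does not fix $x_1$, so $(Q_s|_v)[f|_v]=0$. By (2), $f|_v$ is a regular solution of some member $P$ of the chain. Put $g=f|_{v'}$. Then $y$ divides $P[g]$ and does not divide $\sigma[g]$. Since $y$ does not involve $x_1$, it divides every $\Theta_{r+i}[g]=\partial_1^i(P[g])$.

By (6) and our requirement, $y^\mu$ now divides $\sigma[g]^{W^2}\cdot Q[f]|_{v'}$. As $y$ is prime, $y^\mu$ divides $Q[f]|_{v'}$. This is (I).

We count these conditions. Since $Z_{r+i}$ has weight $i$, at most $\pi(W,\mu)$ monomials in $Z$ are involved. So one triple $(v,s,P)$ imposes at most
$$\mu\,\pi(W,\mu)\,(B+bW^2+1)^{b+1+m}\,n_1\cdots n_j$$
homogeneous linear conditions. There are $N/(n_1\cdots n_j)$ nodes of level $j$, each with at most $Jb$ pairs $(s,P)$. For $\mu\ge2$ the total is therefore at most
$$N\mu\,(W+\mu)^C\,\pi(W,\mu),\tag{7}$$
where $C$ depends only on $b,m,J$.

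Now choose $\mu,W$ by Lemma 3, with this $C$ and with $c=\eta^m/\ell$. Then (4) exceeds the sum of (5) and (7). Linear algebra gives a nonzero $Q_t$ satisfying (P) and (I). The system has size $O(N)$ and can be written down with $N^{O(1)}$ operations.

**Step 4: some equation holds globally.** Fix a close $f$. Let $\mathcal D_t$ be the set of intermediate nodes $v$ such that some $s\le t$ has $Q_s|_v\ne0$ and $Q_s[f]|_v=0$. These sets increase with $t$, starting from $\mathcal D_0=\emptyset$.

Each leaf has $m-1$ intermediate ancestors. So for some $t\le J$, at most $m\eta N$ leaves lie below nodes of $\mathcal D_t\setminus\mathcal D_{t-1}$. Fix this $t$, and suppose for a contradiction that $G=Q_t[f]\ne0$.

Let $E$ consist of three kinds of leaves:

* those with $f(a)\notin L_a$, at most $(\delta-\varepsilon)N$ in number;
* those below a node of $\mathcal D_t\setminus\mathcal D_{t-1}$, at most $m\eta N$ in number;
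* those below an intermediate node $v$ with $Q_t|_v=0$.

To count the third kind, view $Q_t$ as a polynomial in $x_1$ and $Y$, and fix a nonzero coefficient. It has degree at most $\eta n_i$ in $x_i$ for each $i\ge2$, and it vanishes at all these leaves. By the footprint bound there are at most $m\eta N$ of them. Hence
$$|E|\le(\delta-\varepsilon+2m\eta)N<(\delta-2m\eta)N.$$

Lemma 4 applies with $\mu=\mu_t$. Hypothesis 1 is (P). For hypothesis 2, suppose $G|_v=0$ and some leaf below $v$ is outside $E$. Then $Q_t|_v\ne0$, so $v\in\mathcal D_t$. By the definition of $E$ we get $v\in\mathcal D_{t-1}$, and (I) applies. Thus $G$ has a monomial $x^\gamma$ with
$$\prod_i\Big(1-\frac{\gamma_i}{\mu n_i}\Big)_+<\delta-2m\eta.\tag{8}$$

On the other hand, consider
$$\Xi=\Big\{\xi\in[0,1)^m:\prod_i(1-\xi_i)\ge\delta\Big\}.$$
This set is convex, because $\sum\log(1-\xi_i)$ is concave. It contains $0$, and it contains $(e_i/n_i)_i$ for every monomial $x^e$ of $f$ or of a derivative of $f$.

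Each monomial of $G$ is a product of at most $B$ such monomials and one $x$-monomial of $Q_t$. So some $\xi\in\Xi$ satisfies
$$\frac{\gamma_i}{\mu n_i}\le(1+\eta)\xi_i+\eta\le\xi_i+2\eta\qquad\text{for all }i.$$
The left side of (8) is therefore at least $\prod(1-\xi_i)-2m\eta\ge\delta-2m\eta$. This contradiction proves the proposition. ∎

## 5. Proof of Theorem 1

A close $f$ has more than $N-d$ agreements. It is therefore the unique codeword satisfying the linear equations $f(a)=w$ indexed by its *agreement pattern*
$$\{(a,w):w\in L_a,\ f(a)=w\}.$$

First suppose $0<\operatorname{char}\mathbb F\le b_0$. The hypothesis of the theorem gives $|\mathbb M|\le b_0^m$. Some $|\mathbb M|$ of the agreement equations determine $f$, so we can try all choices. From now on assume that Proposition 6 applies.

Apply it $m$ times, with each variable in turn playing the role of $x_1$, and take the chains of the resulting equations. By (2), we obtain a constant number of tuples $(P_1,\dots,P_m)$, where $P_i$ is an $x_i$-equation of constant size and order. Every close $f$ is a regular solution of all members of some tuple. Fix one tuple.

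**Expressing values through finitely many derivatives.** Apply Lemma 5 with $k=m$, and put $H_\gamma^0=H_\gamma|_{Z=0}$. If $f$ solves every $P_i$, then all $\Theta_\beta[f]$ vanish, so
$$H^0_\gamma[f]=\sigma[f]^{\phi(\gamma)}\,\partial^\gamma f .$$

Let $\kappa_i=\max_{e\in\mathbb M}e_i$. For $\gamma\le\kappa$ we have $\phi(\gamma)\le N^2$, and $\gamma!=\prod\gamma_i!$ is invertible in $\mathbb F$. For $a\in S$ and $w\in L_a$ define
$$h_{a,w}=\sum_{\gamma\le\kappa}\frac{(a-x)^\gamma}{\gamma!}\,\sigma^{N^2-\phi(\gamma)}H^0_\gamma\;-\;w\,\sigma^{N^2}.$$

These are at most $\ell N$ polynomials of degree $N^{O(1)}$ in a *constant* number of variables, namely $x$ and the low $Y$'s. They can be computed with $N^{O(1)}$ operations by running (3) with $Z=0$. Indeed, each $\Theta_\gamma$ with $\gamma\le\kappa$ has constant size and involves at most $N$ variables $Y_\beta$, so it has $N^{O(1)}$ terms.

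Let $f$ be a codeword that is a regular solution of every $P_i$. Taylor's formula gives
$$h_{a,w}[f]=\sigma[f]^{N^2}\,(f(a)-w).$$
Since $\sigma[f]\ne0$, there is $\alpha\in\overline{\mathbb F}^{\,m}$ with $\sigma[f](\alpha)\ne0$. At the point $x=\alpha$, $Y_\gamma=\partial^\gamma f(\alpha)$, the zero pattern of the family $(h_{a,w})$ is exactly the agreement pattern of $f$.

**Listing the zero patterns.** Order the family as $h_1,\dots,h_M$. For $i=1,2,\dots,M$, maintain the set of zero patterns of $h_1,\dots,h_i$ over $\overline{\mathbb F}$, by testing both extensions of each previous pattern. By (F1) there are always $N^{O(1)}$ patterns.

A set $I\subseteq\{1,\dots,i\}$ is a zero pattern exactly when the system
$$h_j=0\quad(j\in I),\qquad u\prod_{j\le i,\ j\notin I}h_j=1$$
is solvable over $\overline{\mathbb F}$, where $u$ is a new variable. The system has constantly many variables and degree $N^{O(1)}$. By (F2), its solvability is decided by a linear system over $\mathbb F$ of size $N^{O(1)}$.

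Finally, for each zero pattern, solve the corresponding equations $f(a)=w$ for a codeword $f$. Output the solution if it is unique and close. Doing this for every tuple finds all close codewords. ∎

## 6. Proof of Theorem 2

This section is independent of Sections 3–5. Put $\tau=1/(2\ell mN^2)$, and let $A$ be the least positive integer with $A^2>\ell N(N-d)$. We must find all codewords with $\operatorname{agr}(f)\ge A$.

### 6.1 A univariate subroutine

Let $U\subseteq\mathbb F$ have $n\le N$ elements. A *soft word* is a function $h:U\times\mathbb F\to\mathbb R_{\ge0}$ with $\sum_ch(a,c)\le1$ for each $a$. Functions are stored by listing their nonzero values. For a polynomial $P$, let $u_P$ be the indicator function of its graph on $U$. We use the standard inner product. For $P\ne P'$ we have $\langle u_P,u_{P'}\rangle\le\deg(P-P')$.

Given a rational soft word $h$ and $0\le k<n$, we can find all $P$ of degree at most $k$ with
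$$\langle h,u_P\rangle\ge\max(\|h\|^2,\,k+\tau),\tag{9}$$
and there are $\operatorname{poly}(n/\tau)$ of them. To do so, apply (F3) to $w=\lfloor\lambda h\rfloor$ with $\lambda=4n/\tau$. If $s=\langle h,u_P\rangle$ satisfies (9), then $P$ has score at least $\lambda s-n$. The threshold in (F3) is at most
$$\sqrt{k(\lambda^2\|h\|^2+\lambda n)}\le\tfrac\lambda2(k+\|h\|^2)+\tfrac n2\le\lambda s-\tfrac{3n}2 .$$

The next lemma lists all polynomials scoring above some threshold. It also supplies a soft word that attains the threshold and correlates with polynomials no more than a new codeword would.

**Lemma 7.** *Let $0\le k<n$, let $T$ be a polynomial of degree less than $n$, and let $r:U\times\mathbb F\to\{0,\dots,N\}$. Put $k(P)=\max(k,\deg(P-T))$. In expected polynomial time one can compute an integer $\theta\ge0$ together with:*

1. *the list of all $P$ with $\deg(P-T)\le k$ and $\langle r,u_P\rangle>\theta$, which has size $\operatorname{poly}(n/\tau)$;*
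2. *a soft word $h$ with $\langle r,h\rangle\ge\theta$ and*
$$\|h\|^2\le k+\tau,\qquad\langle h,u_P\rangle\le k(P)+\tau\quad\text{whenever }\deg P<n.\tag{10}$$

*Proof.* Fix an integer $s\ge0$. Call $P$ *wanted* if $\deg(P-T)\le k$ and $\langle r,u_P\rangle\ge s$. We give a procedure that either lists all wanted polynomials, or finds a soft word satisfying (10) and $\langle r,h\rangle\ge s$.

Maintain a set $\Lambda$ of polynomials, initially empty. Let $\Omega$ be the polytope of soft words $h$ supported within the support of $r$ that satisfy
$$\langle r,h\rangle\ge s,\qquad\langle h,u_{P'}\rangle\le k(P')\quad(P'\in\Lambda).$$
If $P\notin\Lambda$ is wanted, then the restriction of $u_P$ to the support of $r$ lies in $\Omega$, because $\deg(P-P')\le k(P')$. So if $\Omega$ is empty, $\Lambda$ contains every wanted polynomial and we stop.

Otherwise use (F4) to find the point $h\in\Omega$ of least norm. It satisfies
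$$\langle h,h'\rangle\ge\|h\|^2\qquad\text{for all }h'\in\Omega.\tag{11}$$
Compute
$$V=\{P:\deg P<n,\ \langle h,u_P\rangle\ge\max(\|h\|^2,\,k(P)+\tau)\}$$
by shifting by $T$ and applying (9) with each degree bound $k,\dots,n-1$. There are three cases.

* If $\|h\|^2\ge k+\tau$, then by (11) every wanted polynomial lies in $\Lambda\cup V$. Stop and list them.
* If $\|h\|^2<k+\tau$ and $V=\emptyset$, then $h$ satisfies (10). Stop and return it.
* Otherwise add one $P\in V$ to $\Lambda$ and repeat.

In the third case the next minimizer $h'$, if there is one, has $\langle h-h',u_P\rangle\ge\tau$. By (11),
$$\|h'\|^2\ge\|h\|^2+\|h'-h\|^2\ge\|h\|^2+\tau^2/n.$$
Soft words have squared norm at most $n$, so there are $O(n^2/\tau^2)$ rounds.

Run the procedure for $s=0,1,2,\dots$. At $s=0$ it returns $h=0$. At $s>nN$ it returns a list. Let $\theta+1$ be the first $s$ at which it returns a list, and take $h$ from the run with $s=\theta$. ∎

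### 6.2 The decoder

Order exponents lexicographically, with the first coordinate most significant. Fix $e\in\mathbb M$. A *prefix* is a polynomial $g$ supported on $\{e'\in\mathbb M:e'>e\}$. A codeword $f$ *extends* $g$ if $f-g$ has no exponent greater than $e$.

For any polynomial $f$, let $f_j\in\mathbb F[x_{j+1},\dots,x_m]$ be its coefficient of $x_1^{e_1}\cdots x_j^{e_j}$, with $f_0=f$. Given a prefix $g$ and a node $v$ of level $j\ge1$, let $T_v$ consist of the terms of $g_{j-1}(x_j,v)$ of degree greater than $e_j$.

If $f$ extends $g$, then the univariate polynomial $P=f_{j-1}(x_j,v)$ satisfies
$$\deg(P-T_v)\le e_j,\qquad[x_j^{e_j}]P=f_j(v),\qquad P(a)=f_{j-1}(a,v).\tag{12}$$

Working from the leaves upwards, we compute for each node $v$ an integer $\beta_v\ge0$ and a function $r_v:\mathbb F\to\mathbb N$.

At a leaf $a$, put $\beta_a=0$ and let $r_a$ be the indicator of $L_a$.

At a node $v$ of level $j\ge1$, apply Lemma 7 with $U=S_j$, $k=e_j$, $T=T_v$ and $r(a,c)=r_{(a,v)}(c)$. It returns $\theta$, a list, and a soft word $h_v$. Put
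$$\beta_v=\theta+\sum_{a\in S_j}\beta_{(a,v)},\qquad r_v(c)=\max_P\,(\langle r,u_P\rangle-\theta)_+ ,$$
where $P$ ranges over polynomials with $\deg(P-T_v)\le e_j$ and $[x_j^{e_j}]P=c$. The list determines $r_v$, whose support has size $\operatorname{poly}(N/\tau)$.

Introduce a blank symbol $\bot$, with $r_v(\bot)=0$. A *candidate* is a pair $(g,c)$ with $g$ a prefix and $c\in\mathbb F\cup\{\bot\}$. Its *value* is $\beta_{\rm root}+r_{\rm root}(c)$.

**Algorithm.** Process $e\in\mathbb M$ in decreasing order, starting with the single prefix $0$. At step $e$, replace each current prefix $g$ by all polynomials $g+cx^e$ such that $c\in\mathbb F$ and $(g,c)$ has value at least $A$. At the end, output the polynomials with agreement at least $A$.

If $f$ extends $g$, then (12) and induction on the level show that $\beta_v+r_v(f_j(v))$ is at least the number of agreements of $f$ below $v$. So no codeword with agreement at least $A$ is lost. It remains to bound the running time.

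### 6.3 Few candidates survive

A candidate $(g,c)$ defines a random labelling of the tree by $\mathbb F\cup\{\bot\}$. The root has label $c$. Suppose a non-leaf node $v$ has label $c'$.

* If $r_v(c')>0$, fix a polynomial $P$ attaining the maximum that defines $r_v(c')$. Label each child $(a,v)$ by $P(a)$.
* Otherwise label the children independently. The child $(a,v)$ receives $c''\in\mathbb F$ with probability $h_v(a,c'')$, and $\bot$ with the remaining probability.

Given that $v$ has label $c'$, the expected number of leaves $a$ below $v$ with label in $L_a$ is at least $\beta_v+r_v(c')$. This follows by induction on the level, using $\langle r,h_v\rangle\ge\theta$ in the second case. In particular $r_v\le N$, as Lemma 7 requires.

Call two candidates *separated* unless they are the same pair $(g,c)$ with $c\in\mathbb F$. Thus $(g,\bot)$ is separated from itself. Two labellings *match* at a node if they give it the same label and that label lies in $\mathbb F$.

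**Lemma 8.** *For independent labellings from separated candidates $(g,c)$ and $(g',c')$, the expected number of mismatched leaves is at least $d-m\tau N$.*

*Proof.* Use primes for objects belonging to the second candidate. Condition on the two labels at a node $v$ of level $i\ge1$. The expected number of matching children is an inner product $\langle y,y'\rangle$, where $y$ is $h_v$ or some $u_P$, and $y'$ is $h'_v$ or some $u_{P'}$. We need two bounds on it.

*(a) If $T_v=T'_v$ and $v$ is mismatched, then $\langle y,y'\rangle\le e_i+\tau$.* If both labellings use polynomials, these have different coefficients of $x_i^{e_i}$, so $\deg(P-P')=e_i$. If exactly one does, use the second inequality in (10). If neither does, use the first inequality in (10) and Cauchy–Schwarz.

*(b) If $\deg(T_v-T'_v)=k>e_i$, then $\langle y,y'\rangle\le k+\tau$, whatever the labels at $v$.* Here $P-P'$, $P-T'_v$ and $P'-T_v$ all have degree $k$, and the same three cases apply.

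Let $M_i$ be the expected number of mismatched nodes of level $i$. By (a), if $T_v=T'_v$ throughout level $i$, then
$$M_{i-1}\ge(n_i-e_i-\tau)M_i.\tag{13}$$

If $g=g'$, the root is mismatched and (13) holds at every level. In this case put $e^*=e$.

If $g\ne g'$, let $e^*\in\mathbb M$ be the leading exponent of $g-g'$. Then $e^*>e$. Let $j$ be the first index with $e^*_j\ne e_j$, so that $e_j^*>e_j$. At each level $i<j$ we have $T_v=T'_v$, because all exponents contributing to these polynomials exceed $e^*$. So (13) holds at these levels.

At level $j$, the polynomial $T_v-T'_v$ has degree at most $e_j^*$. Its coefficient of $x_j^{e_j^*}$ is a polynomial in $v$ with leading exponent $(e^*_{j+1},\dots,e^*_m)$. By the footprint bound, (b) applies with $k=e_j^*$ at no fewer than $\prod_{i>j}(n_i-e^*_i)$ nodes. Hence
$$M_{j-1}\ge(n_j-e_j^*-\tau)\prod_{i>j}(n_i-e_i^*).$$

In both cases we conclude that
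$$M_0\ge\prod_{i=1}^m(n_i-e^*_i-\tau)\ge(1-\tau)^md\ge d-m\tau N.\qquad∎$$

Now take $K$ pairwise separated candidates, each of value at least $A$. Let $y_i(a,c)$, for $a\in S$ and $c\in\mathbb F$, be the probability that the $i$th labelling gives the leaf $a$ the label $c$. Let $\chi$ be the indicator of $\{(a,c):c\in L_a\}$. Then
$$\|\chi\|^2\le\ell N,\qquad\langle\chi,y_i\rangle\ge A,\qquad\|y_i\|^2\le N .$$
Lemma 8 gives $\langle y_i,y_j\rangle\le N-d+m\tau N$ for $i\ne j$. By Cauchy–Schwarz,
$$K^2A^2\le\ell N\Big\|\sum_iy_i\Big\|^2\le K\ell N^2+K^2\big(\ell N(N-d)+\tfrac12\big).$$
Since $A^2\ge\ell N(N-d)+1$, we obtain $K\le2\ell N^2$.

A candidate $(g,\bot)$ may be repeated any number of times in this argument, so its value is less than $A$. Every surviving $c$ therefore lies in the computed support of $r_{\rm root}$, and at most $2\ell N^2$ prefixes survive each step.

There are at most $N$ steps, and each prefix requires fewer than $N$ calls to Lemma 7. This proves Theorem 2. ∎

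## References

[AGG] O. Alrabiah, R. Goyal, V. Guruswami, *Combinatorial limitations of list-decoding Reed–Solomon codes*, arXiv:2611.07607.

[AS] D. Augot, M. Stepanov, *A note on the generalisation of the Guruswami–Sudan list decoding algorithm to Reed–Muller codes*, in Gröbner Bases, Coding, and Cryptography, Springer, 2009.

[BCPZZ] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng, *Algorithmic list decoding of Reed–Solomon codes up to capacity*, arXiv:2609.08005.

[BHKS] S. Bhandari, P. Harsha, M. Kumar, M. Sudan, *Decoding multivariate multiplicity codes on product sets*, STOC 2021.

[BL] A. Bhowmick, S. Lovett, *List decoding Reed–Muller codes over small fields*, arXiv:1407.3433.

[DS] I. Dumer, K. Shabunov, *Soft-decision decoding of Reed–Muller codes: recursive lists*, IEEE Trans. Inform. Theory 52 (2006).

[GGR] P. Gopalan, V. Guruswami, P. Raghavendra, *List decoding tensor products and interleaved codes*, SIAM J. Comput. 40 (2011).

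[GS] V. Guruswami, M. Sudan, *Improved decoding of Reed–Solomon and algebraic-geometry codes*, IEEE Trans. Inform. Theory 45 (1999).

[GT] O. Geil, C. Thomsen, *Weighted Reed–Muller codes revisited*, arXiv:1108.6185.

[HKS] P. Harsha, M. Kumar, R. Saptharishi, *Reed–Solomon codes at capacity: algorithmic list-decoding and proximity gaps*, arXiv:2610.08610.

[J] F. G. Jeronimo, *Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes*, arXiv:2609.05870.

[JST] F. G. Jeronimo, S. Srivastava, M. Tulsiani, *List decoding of Tanner and expander amplified codes from distance certificates*, arXiv:2311.02263.

[KK] J. Y. Kim, S. Kopparty, *Decoding Reed–Muller codes over product sets*, Theory of Computing 13 (2017); arXiv:1511.07488.

[Kol] J. Kollár, *Sharp effective Nullstellensatz*, J. Amer. Math. Soc. 1 (1988).

[Kop] S. Kopparty, *List-decoding multiplicity codes*, Theory of Computing 11 (2015).

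[KTK] M. K. Kozlov, S. P. Tarasov, L. G. Khachiyan, *The polynomial solvability of convex quadratic programming*, USSR Comput. Math. Math. Phys. 20 (1980).

[KV] R. Koetter, A. Vardy, *Algebraic soft-decision decoding of Reed–Solomon codes*, IEEE Trans. Inform. Theory 49 (2003).

[PW] R. Pellikaan, X.-W. Wu, *List decoding of q-ary Reed–Muller codes*, IEEE Trans. Inform. Theory 50 (2004).

[RBG] L. Rónyai, L. Babai, M. K. Ganapathy, *On the number of zero-patterns of a sequence of polynomials*, J. Amer. Math. Soc. 14 (2001).

[V] S. Venkitesh, *Polynomials, divided differences, and codes*, arXiv:2412.01755.
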